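\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\An}{\mathbb A}
\newcommand{\Occ}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\md}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\step}[1]{\medskip\noindent\underline{\textsc{Step #1}:}\ }

\title{\bf Sharp noise sensitivity of planar Boolean percolation\\ under a second moment condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
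\maketitle

\begin{abstract}
We consider the critical planar Poisson Boolean model under the Ornstein--Uhlenbeck dynamics. For every radius distribution with a finite second moment, we prove that the crossing of a box of size $L$ exhibits sharp noise sensitivity at time-scale $1/(L^2\alpha_4(L))$, where $\alpha_4$ is the $4$-arm probability. The moment condition is optimal. Bhattacharjee, Peccati and Yogeshwaran obtained sharp noise instability for unit discs, and left open both sharp sensitivity and the case of unbounded radii. We also determine, up to constant factors, the covariance of the crossing event at all times and the lower tail of its spectral point process. Both estimates contain a term due to large discs which has no counterpart on the lattice.
\end{abstract}

\noindent{\bf AMS 2020 Classification:} 60K35, 60D05, 60G55, 82B43, 82C43.

\section{Introduction}

\subsection{Overview}

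Let $\mu$ be a probability measure on $(0,\infty)$ such that
\begin{equation}\label{e:mom}
\int r^2\,\mu(\md r)<\infty .
\end{equation}
We identify $b=(x,r)\in\R^2\times(0,\infty)$ with the closed disc $B_r(x)$. Let $\eta$ be a Poisson process of discs with intensity $\nu=\lambda_c\,\md x\,\mu(\md r)$, where $\lambda_c\in(0,\infty)$ is the critical intensity. The union $\Occ$ of its discs is the {\bf occupied region}, and the complement is the {\bf vacant region}. Without \eqref{e:mom}, the plane is covered at every positive intensity \cite{Hall}. Under the {\bf Ornstein--Uhlenbeck dynamics}, $\eta^t$ is obtained by keeping each disc of $\eta$ with probability $e^{-t}$ and adding an independent Poisson process of intensity $(1-e^{-t})\nu$. Let $f_L$ be the $\pm1$-indicator of an occupied left-right crossing of $W_L=[-L,L]^2$. We ask how large $t$ must be for $f_L(\eta)$ and $f_L(\eta^t)$ to be nearly independent.

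For lattice percolation, this question goes back to Benjamini, Kalai and Schramm \cite{BKS}. Garban, Pete and Schramm \cite{GPS} gave the sharp answer, and Tassion and Vanneuville \cite{TV} found a second proof by differential inequalities. For Voronoi percolation, see \cite{Van,BPY}. The Boolean model was shown to be noise sensitive in \cite{ABGM} for unit discs, and in \cite{LPY} for radii with a moment of order $2+\eps$. These results do not identify the time-scale.

The closest earlier work is that of Bhattacharjee, Peccati and Yogeshwaran \cite{BPY}. For unit discs, they prove {\bf sharp noise instability}: the probability that $f_L(\eta)\ne f_L(\eta^{t_L})$ tends to $0$ if $t_LL^2\alpha_4(L)\to0$, and stays away from $0$ if $t_LL^2\alpha_4(L)\to\infty$. They leave open whether the two variables decorrelate in the second regime, which is {\bf sharp noise sensitivity}. They also leave open the extension of their theorem to unbounded radii. We settle both problems.

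\subsection{Main results}

Write $B_r=B_r(0)$ and $\An(r,R)=\{y:r\le|y|\le R\}$. A connected set {\bf crosses} an annulus if it meets both boundary circles, and an {\bf arm} is an occupied or vacant crossing path. Let $A_4(r,R)$ be the event that at least two components of $\Occ\cap\An(r,R)$ cross, or equivalently that there are four arms of alternating types. Set $\alpha_4(r,R)=\P(A_4(r,R))$ and $\alpha_4(R)=\alpha_4(1,R)$. Arm events hold by convention when $r\ge R$.

\begin{theorem}[Sharp noise sensitivity]\label{t:sharp}
Assume \eqref{e:mom}. As $L\to\infty$,
\begin{align*}
\Cov(f_L(\eta),f_L(\eta^{t_L}))\to0\quad&\Longleftrightarrow\quad t_LL^2\alpha_4(L)\to\infty,\\
\P(f_L(\eta)\ne f_L(\eta^{t_L}))\to0\quad&\Longleftrightarrow\quad t_LL^2\alpha_4(L)\to0 .
\end{align*}
\end{theorem}

This follows from two-sided estimates. Define the {\bf sensitivity length}
\[
\ell(t)=\inf\{r\ge1:r^2\alpha_4(r)\ge1/t\},\qquad \ell(0)=\infty,
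\]
and set
\[
\Phi_L(r)=\begin{cases}(L/r)^2\alpha_4(r,L)^2,&1\le r\le L,\\ 1,&r>L,\end{cases}
\qquad
\Lambda_L=\int_{[1,\infty)}r^2\,\Phi_L(r)\,\mu(\md r).
\]
Unless stated otherwise, the positive constants $c,C$, and those implicit in $\lesssim,\gtrsim,\asymp$, depend only on $\mu$.

\begin{theorem}[Covariance up to constants]\label{t:cov}
Assume \eqref{e:mom}. For all $L\ge1$ and $t\ge0$,
\begin{align}
\Cov(f_L(\eta),f_L(\eta^t))&\asymp e^{-t}\big(\Phi_L(\ell(t))+\Lambda_L\big),\label{e:cov}\\
\P(f_L(\eta)\ne f_L(\eta^t))&\asymp\min\{1,tL^2\alpha_4(L)\}.\label{e:flip}
\end{align}
\end{theorem}

Let $\gamma_L$ be the {\bf spectral point process} of $f_L$ introduced in \cite{BPY}. We only need the law of its size: $\P(|\gamma_L|=n)$ is the squared norm of the projection of $f_L$ on the $n$-th Wiener--It\^o chaos. Its lower tail is the missing estimate identified in \cite{BPY}.

\begin{theorem}[Lower tail of the spectrum]\label{t:tail}
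Assume \eqref{e:mom}. For all $L,n\ge1$,
\[
\E|\gamma_L|\asymp L^2\alpha_4(L),\qquad
\P(0<|\gamma_L|\le n)\asymp\Phi_L(\ell(1/n))+\Lambda_L .
\]
\end{theorem}

\begin{remark}
The following facts are consequences of \eqref{e:static}, \eqref{e:u} and \eqref{e:Phi} below.
\begin{enumerate}
\item[(i)] Using square annuli, as in \cite{BPY}, changes $\alpha_4$ by a bounded factor.
\item[(ii)] One has $\Phi_L(1)\lesssim\Phi_L(r)\lesssim r^2\Phi_L(1)$. Hence $\Lambda_L$ can be omitted if $\mu$ has a fourth moment, in particular for unit discs. The estimates then have the same form as in \cite{GPS,TV}.
\item[(iii)] In general $\Lambda_L$ is needed. If $\mu([r,\infty))=(r\log r)^{-2}$ for large $r$, then $\Lambda_L\gtrsim1/\log L$ for large $L$, whereas $\Phi_L(\ell(t))$ decays polynomially for fixed $t>0$.
\end{enumerate}
\end{remark}

We follow the strategy of \cite{TV}, a route suggested in \cite{BPY}. In particular, the differential inequality and the argument for superquadratic decay in Section \ref{ss:diff} are adapted from \cite{TV}. The main work lies in two inputs.

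The first is quasi-multiplicativity for pairs of correlated configurations, which on the lattice is due to \cite{GPS}. We deduce it from a static gluing lemma, using an iteration over scales that goes back to Kesten \cite{Kes}. We explore whole occupied components and never condition on a lowest crossing. For related static results, see \cite{MS,BPY} for unit discs, \cite{GNQ} for loop-soup clusters, and \cite{GMM}.

The second is a bound on the effect of large discs on arm events. It is in the spirit of the four-arm stability theorem of van den Berg and Nolin \cite{BN} for heavy-tailed impurities.

Section \ref{s:prel} collects preliminaries, and Sections \ref{s:qm} and \ref{s:wild} provide the two inputs. Section \ref{s:dyn} estimates dynamical arm probabilities, and Section \ref{s:main} proves the theorems. A static boundary estimate is proved in the Appendix.

\section{Preliminaries}\label{s:prel}

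We use the Mecke formula, the chaos expansion, Mehler's formula and the FKG inequality for Poisson processes, all of which can be found in \cite{LP}. For a set $\cS$ of discs, $\eta_\cS$ is the restriction of $\eta$ to $\cS$. Events are identified with their indicators.

\subsection{The noise seminorms}

For bounded $F$, let $Q_t(F)=\E[F(\eta)F(\eta^t)]$, $Q_\infty(F)=(\E F)^2$ and $\|F\|_t=Q_t(F)^{1/2}$. Let $D_bF(\eta)=F(\eta+\delta_b)-F(\eta)$ be the {\bf add-one cost}. If $F$ has chaos kernels $g_n$, then $Q_t(F)=\sum_ne^{-nt}n!\|g_n\|^2$. The following properties hold for $t\in[0,\infty]$.
\begin{itemize}
\item[(N1)] $\|\cdot\|_t$ is a seminorm, non-increasing in $t$, and $\|F\|_t\le\|G\|_t$ if $|F|\le G$.
\item[(N2)] $\|FG\|_t=\|F\|_t\|G\|_t$ if $F$ and $G$ depend on disjoint sets of discs.
\item[(N3)] $\|\E[F\mid\eta_\cS]\|_t\le\|F\|_t$, and $\|A\|_t\le\|\P(A\mid\eta_\cS)^{1/2}\|_t$ for every event $A$.
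\end{itemize}
For the first part of (N3), note that conditioning restricts $g_n$ to $\cS^n$. The second part is the Cauchy--Schwarz inequality, applied conditionally on $(\eta_\cS,\eta^t_\cS)$. If $F$ depends on a set of discs of finite $\nu$-measure, the chaos expansion also gives
\begin{equation}\label{e:russo}
-\frac{\md}{\md t}Q_t(F)=e^{-t}\int Q_t(D_bF)\,\nu(\md b).
\end{equation}

\subsection{Crossing estimates and tame discs}

Ahlberg, Tassion and Teixeira \cite[Theorem 1.1]{ATT} proved the following {\bf RSW bound} under \eqref{e:mom}. For each $a>0$, the probability of an occupied left-right crossing of $[0,ak]\times[0,k]$ is bounded away from $0$ and $1$, uniformly in $k\ge1$. By duality, the same holds for vacant crossings.

Fix $\rho\in(0,1/2]$ with $\mu([\rho,1/\rho])>0$. A disc $(x,r)$ is {\bf tame} if $r\le\max\{1/\rho,|x|/100\}$, and {\bf wild} otherwise. Tameness with respect to another centre is defined by translation. Let $\Occ^\circ$ be the union of the tame discs of $\eta$. By \eqref{e:mom}, the set of wild discs has finite $\nu$-measure. Moreover, for each $\eps>0$,
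\begin{equation}\label{e:big}
\nu\{(x,r):r\ge\eps k,\ B_r(x)\cap B_k\neq\emptyset\}\longrightarrow0\qquad(k\to\infty).
\end{equation}
Thus, for fixed $M$, deleting the wild discs or the discs of radius at least $\eps k$ changes $\Occ\cap\An(k,Mk)$ with probability $o(1)$. We use this freely.

A {\bf ring} of width $w$ at $y$ consists of a circuit around $y$ in $y+\An(w,2w)$ and an arm of the same type across $y+\An(w/2,3w)$. For large $w$, a vacant ring exists with probability at least $c$, and so does an occupied ring made of discs of radius at most $w$. Two rings of the same type intersect if their centres are within $w/10$ and their widths within $w/100$ of each other. By FKG, a chain of $n$ such rings has probability at least $c^n$.

Circuits in well-separated annuli give $c_0\in(0,1)$ such that, for $1\le r\le R$ and $M\ge1$,
\begin{align}
\P(\R^2\setminus\Occ^\circ\text{ contains an arm across }\An(r,R))&\le C(r/R)^{c_0},\label{e:vac}\\
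\limsup_{k\to\infty}\P(\Occ\text{ contains an arm across }\An(k,Mk))&\le CM^{-c_0}.\label{e:occ}
\end{align}

For $\rho\le r<R$, let $U(r,R)$ be the following event. In each cone $\{\pm y_1\ge2|y_2|\}$, the set $\Occ^\circ$ contains a path from $B_r$ to $\partial B_R$. In addition, its complement contains a path from the top to the bottom of $B_R$ inside $B_{r/2}\cup\{|y_2|\ge2|y_1|\}$. There is $\beta<\infty$ such that
\begin{equation}\label{e:poly}
\P(U(r,R))\ge c(r/R)^\beta .
\end{equation}
For $r$ above a large constant $r_0$, use chains of rings along the axes, of width $(r\vee|y|)/1000$ at $y$. The occupied and vacant chains depend on disjoint sets of tame discs. For $r<r_0$, start the chains at distance $r_0$ from the origin. Then require that no tame disc meets $\{0\}\times[-2r_0,2r_0]$, and cover $\pm[\rho,2r_0]\times\{0\}$ by discs of radius in $[\rho,1/\rho]$ that miss the vertical axis. This costs a constant factor.

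Let $A_4^\circ(r,R)$ be the $4$-arm event for $\Occ^\circ$. Let $A_4^*(r,R)$ be the event that the $4$-arm event holds for the union of $\Occ^\circ$ with some subfamily of the wild discs of $\eta$. Set
\[
\pi_t(r,R)=Q_t(A_4^\circ(r,R)),\qquad\pi_t^*(r,R)=Q_t(A_4^*(r,R)).
\]

\subsection{Components and boundary arms}

\begin{lemma}\label{l:comp}
Let $U\subset\R^2$ be compact, and let $\cS$ be a set of discs whose intersections with $U$ are connected. Identify each component $\cC$ of $\Occ(\eta_\cS)\cap U$ with the family of discs forming it. If $\phi\ge0$ and the events $V_\cC$ are decreasing, then
\[
\E\sum_\cC\phi(\cC)\,\mathbf 1\{\eta_\cS\setminus\cC\in V_\cC\}\ \ge\ \E\sum_\cC\phi(\cC)\,\mathbf P(V_\cC),
\]
where $\mathbf P$ is the law of $\eta_\cS$.
\end{lemma}

\begin{proof}
For a finite family $\cC$ connected in $U$, let $N(\cC)$ be the set of discs that meet it in $U$. By the multivariate Mecke formula, the left-hand side is
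\[
\sum_{n\ge1}\frac1{n!}\int\phi(\cC)\,e^{-\nu(\cS\cap N(\cC))}\,\P(\eta_{\cS\setminus N(\cC)}\in V_\cC)\,\nu^n(\md\cC),
\]
the integral being over connected families in $\cS$. The right-hand side is the same expression with $\eta_\cS$ in place of $\eta_{\cS\setminus N(\cC)}$.
\end{proof}

Take for $V_\cC$ the existence of a vacant circuit in $\An(k,3k/2)$. At most one component $\cC$ crossing this annulus satisfies $\eta_\cS\setminus\cC\in V_\cC$. Hence, for large $k$,
\begin{equation}\label{e:number}
\E\,\#\{\cC:\cC\text{ crosses }\An(k,3k/2)\}\le C .
\end{equation}

Let $H_1(r,R)$ be the event that $\An(r,R)$ has three arms of alternating types in the upper half-plane. Let $H_0(r,R)$ be the event that it has an occupied and a vacant arm in the first quadrant. The index is the dimension of the relevant part of $\partial W_L$, a side or a corner. The next bound is proved in the Appendix, using only the present section and Lemma \ref{l:glue}.

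\begin{prop}\label{p:bdry}
For $d\in\{0,1\}$ and $M\ge1$, one has $\limsup_{k\to\infty}\P(H_d(k,Mk))\le CM^{-d-1}$.
\end{prop}

\begin{remark}\label{r:arms}
Suppose that $W_L$ is not crossed, but becomes crossed when $B_r(z)$ is made occupied. Then $B_r(z)$ meets, or is joined in $W_L$ to, each of the four sides. The paths to the vertical sides are occupied and the other two are vacant. Let $d_1\le d_2$ be the numbers $||z_1|-L|$ and $||z_2|-L|$, in increasing order. For $r\le s<s'\le L/2$, the annulus $z+\An(s,s')$ therefore contains:
\begin{itemize}
\item[--] four alternating arms, if $s'<d_1$;
\item[--] three alternating arms in the half-plane of the nearest side, if $2d_1\le s$ and $s'<d_2$;
\item[--] two arms of opposite types in the quadrant of the nearest corner, if $2d_2\le s$.
\end{itemize}
The last two events are contained in congruent copies of $H_1(2s,s'/2)$ and $H_0(2s,s'/2)$.
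\end{remark}

\section{Dynamical quasi-multiplicativity}\label{s:qm}

\begin{prop}\label{p:qm}
Uniformly in $t\in[0,\infty]$,
\begin{align}
\pi_t(r,L)&\asymp\pi_t(r,s)\,\pi_t(s,L)&&(\rho\le r\le s\le L),\label{e:qm}\\
Q_t(D_{(z,r)}f_L)&\gtrsim\pi_t(r,L)&&(L\ge1,\ r\ge\rho,\ |z|\le L/10).\label{e:pivlow}
\end{align}
\end{prop}

We deduce this from a gluing lemma for a single configuration. Let $R'\ge2^{10}R$. The data are:
\begin{itemize}
\item[--] compact semialgebraic sets $\Omega\supset\An(R/2,2R')$ and $Z\subset\Omega\setminus B_{2R'}$;
\item[--] a set $\cI$ of pairs of points of $B_{R/2}$, which may depend on $\Occ^\circ\cap B_{R/2}$;
\item[--] a set $\cI'$ of pairs of points of $\{|y|\ge2R'\}$.
\end{itemize}
Put $X=(\Occ^\circ\cup Z)\cap\Omega$. For $R/2\le s\le2R'$, let $I(s)$ be the event that the points of some pair in $\cI$ lie in distinct components of $X\cap B_s$, both meeting $\partial B_s$. Define $I'(s)$ in the same way from $\cI'$ and $X\cap\{|y|\ge s\}$. Let $G$ be the event that, for some $(p_1,p_2)\in\cI$ and $(p_1',p_2')\in\cI'$, one component of $X$ contains $p_1,p_1'$ and another contains $p_2,p_2'$. Finally, let $\cF$ be generated by the tame discs centred outside $\An(R,R')$, and set
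\[
q=\P(I(8R)\mid\cF),\qquad q'=\P(I'(R'/8)\mid\cF).
\]

\begin{lemma}[Gluing]\label{l:glue}
There is $\beta<\infty$ with the following property. For every $\delta>0$ there are $c_\delta,R_\delta>0$ such that, for $R\ge R_\delta$ and all data as above,
\[
\P(G\mid\cF)\ge c_\delta(R/R')^\beta(q-\delta)_+(q'-\delta)_+ .
\]
\end{lemma}

It is important that $\beta$ does not depend on $\delta$. We take the same $\beta$ here and in \eqref{e:poly}.

\begin{proof}[Proof of Proposition \ref{p:qm}]
Consider deterministic data. Since $q\le\mathbf 1_{I(R/2)}$, we have
\[
\sqrt q\le\sqrt{2\delta}\,\mathbf 1_{I(R/2)}+\delta^{-1}(q-\delta)_+ .
\]
By (N3), $\|(q-\delta)_+\|_t\ge\delta(\|I(8R)\|_t-\sqrt{2\delta}\|I(R/2)\|_t)$, and similarly for $q'$. The variables $q,q'$ depend on disjoint sets of discs. After renaming $\delta$, Lemma \ref{l:glue} and (N1)--(N3) give
\begin{equation}\label{e:gluenorm}
\|G\|_t\ge c_\delta\Big(\frac R{R'}\Big)^\beta\big(\|I(8R)\|_t-\delta\|I(R/2)\|_t\big)_+\big(\|I'(R'/8)\|_t-\delta\|I'(2R')\|_t\big)_+ .
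\end{equation}
Let $\hat A(r,s)$ be the event that two components of $\Occ^\circ\cap B_s$ cross $\An(r,s)$. Let $\varphi(s)$ denote either $\|A_4^\circ(r,s)\|_t$ or $\|\hat A(r,s)\|_t$, and let $\psi(s)=\|A_4^\circ(s,L)\|_t$.

\step{1} We show that $\varphi(16s)\gtrsim\varphi(s)$, and that $\psi(s)\gtrsim\psi(16s)$ for large $s$.

Apply \eqref{e:gluenorm} with $\Omega=\An(r,2R')$ or $B_{2R'}$, and with $Z=\emptyset$, $\cI=B_r\times B_r$, $\cI'=(\partial B_{2R'})^2$. Then $\|G\|_t=\varphi(2R')$, and the last factor is at least $c$ for small $\delta$, by \eqref{e:poly}. Fix such a $\delta\le16^{-\beta}/2$ and write $\varphi_n=\varphi(16^n(r\vee R_\delta))$. We obtain
\[
\varphi_{j+1}\le\delta\varphi_j+C16^{\beta(N-j)}\varphi_N\qquad(N\ge j+3).
\]
Iterating over $j<n$ with $N=n+2$ gives $\varphi_n\le\delta^n+C\varphi_{n+2}$. By \eqref{e:poly}, $\delta^n\lesssim\varphi_{n+2}$. This proves the claim for $\varphi$, bounded scales being covered by \eqref{e:poly}.

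For $\psi$, take $\Omega=\An(R/2,L)$, $\cI=(\partial B_{R/2})^2$ and $\cI'=(\partial B_L)^2$. The numbers $\psi(16^{-n}L)$ satisfy the same recursion as long as $16^{-N}L\ge R_\delta$, and the same conclusion follows.

\step{2} Take $\Omega=\An(r,L)$ or $B_L$, $\cI=B_r\times B_r$, $\cI'=(\partial B_L)^2$, $R=2s$ and $R'=2^{10}R$. Choose a new $\delta$, small compared with the constants of Step 1. If $s$ exceeds a constant $s_0$ and $2^{12}s\le L$, then \eqref{e:gluenorm} gives
\begin{equation}\label{e:super}
\varphi(L)\gtrsim\varphi(s)\psi(s).
\end{equation}
If $2^{12}s>L$, this follows from Step 1. If $s\le s_0$, it follows from the case $s=2s_0\wedge L$ and \eqref{e:poly}. This proves the lower bound in \eqref{e:qm}. For large $s$, (N2) gives $\pi_t(r,L)\le\pi_t(r,s)\pi_t(2s,L)$, and Step 1 gives the upper bound. For bounded $s$, use \eqref{e:poly}.

\step{3} In \eqref{e:pivlow} we may assume $r\le L/2$, by monotonicity. Move $z$ to the origin and let $\Omega=W_L-z$. Let $Z$ be the union of its vertical sides, and let $G$ be the event that these sides lie in distinct components of $X$, both meeting $B_r$. On $G$, if there is no wild disc, the add-one cost equals $2$. By (N2), it suffices to show that $Q_t(G)\gtrsim\pi_t(r,L)$.

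If $L/r$ is bounded, this follows from \eqref{e:poly}. Otherwise apply \eqref{e:gluenorm} with $R'=L/4=2^{10}R$, $\cI=B_r\times B_r$, and $\cI'$ consisting of the pair of midpoints of the two sides. By \eqref{e:poly} and Step 1, $\|G\|_t\gtrsim\|\hat A(r,L)\|_t$. Finally, \eqref{e:super} with $s=2r$ gives $\|\hat A(r,L)\|_t^2\gtrsim\pi_t(r,L)$.
\end{proof}

\subsection{Proof of Lemma \ref{l:glue}}

Only tame discs are considered. We use a small absolute constant $\theta>0$, then a small $\eps=\eps(\delta)$, and finally take $R_\delta$ large. Set
\[
h(s)=\min\{\eps R+(s-4R)_+,\ \eps R'+(R'/4-s)_+\},\qquad w(s)=\theta h(s).
\]
The function $h$ is $1$-Lipschitz. It satisfies $\eps s/8\le h(s)\le s$ on $[2R,R'/2]$, and $h(s)\ge s/2$ on $[8R,R'/8]$.

\step{1} \emph{Isolated endpoints.} For each crossing component $\cC$ of $\Occ^\circ\cap\An(2R,4R)$, choose $a(\cC)\in\cC\cap\partial B_{4R}$ as a function of $\cC$. Call the inner side {\bf good} if:
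\begin{itemize}
\item[--] all discs meeting $\partial B_{4R}$ have radius at most $\theta\eps R$;
\item[--] for each such $\cC$, no other component meets both $B_{\eps R}(a(\cC))$ and $\partial B_{2R}$.
\end{itemize}
The intersection of a disc with a round annulus is connected. We can thus apply Lemma \ref{l:comp}, with $V_\cC$ the absence of an occupied arm across $a(\cC)+\An(\eps R,R)$. By \eqref{e:occ} and \eqref{e:number}, the expected number of $\cC$ violating the second condition is at most $C\eps^{c_0}$. Together with \eqref{e:big}, this shows that the inner side is good with probability at least $1-\delta$.

Define goodness of the outer side in the same way in $\An(R'/4,R'/2)$, with endpoints on $\partial B_{R'/4}$ and $\eps R'$ in place of $\eps R$. Goodness is independent of $\cF$, and the two sides are conditionally independent. Hence
\begin{equation}\label{e:good}
\P(I(8R),\ I'(R'/8),\ \text{both sides good}\mid\cF)\ge(q-\delta)_+(q'-\delta)_+ .
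\end{equation}

\step{2} \emph{Making the other components small.} Reveal the discs meeting $B_{2R}$. Then reveal, recursively, all discs meeting a revealed disc at a point of $B_{4R}$. Let $K$ be the part of $\Omega$ covered by these discs. Similarly, start from the discs meeting $\{|y|\ge R'/2\}$ and explore in $\{|y|\ge R'/4\}$. Let $K'$ be the union of $Z$ and the part of $\Omega$ covered by this second family. The revealed information contains $\cF$. Given this information, the unrevealed discs form a Poisson process whose intensity is a restriction of $\nu$. Call the components of their union {\bf islands}.

Let $E$ be the event that $K\subset B_{4R+2\theta\eps R}$ and that there are $(p_1,p_2)\in\cI$ and $a_1,a_2\in\partial B_{4R}$ such that:
\begin{itemize}
\item[(a)] $|a_1-a_2|\ge\eps R$, and $K$ connects $a_i$ to $p_i$ and to every point of $K\cap B_{\eps R/2}(a_i)$;
\item[(b)] $X\cap B_{8R}$ does not connect $a_1$ to $a_2$.
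\end{itemize}
If $I(8R)$ holds and the inner side is good, then $E$ holds. Indeed, the component of $p_i$ in $X\cap B_{4R}$ contains a crossing component $\cC_i$, and we take $a_i=a(\cC_i)$. A revealed disc meeting $B_{\eps R/2}(a_i)$ contains a point of $B_{\eps R}(a_i)$ that is connected to $\partial B_{2R}$ in $\Occ^\circ\cap\An(2R,4R)$. By goodness, this point belongs to $\cC_i$.

Define $E'$ symmetrically, with $K'$, $p_i'$ and $a_i'\in\partial B_{R'/4}$. Condition (a) is determined by the revealed discs, and (b) is decreasing. So $E\cap E'$ is a decreasing function of the unrevealed discs.

Cover $\An(2R,R'/2)$ by at most $C_\eps+C\log(R'/R)$ balls $B_{w(|y|)/10}(y)$. Let $V$ be the event that each of them is surrounded, within twice its radius, by a circuit avoiding all islands. On $V$, an island containing $y$ has diameter at most $w(|y|)$. By RSW and FKG for the unrevealed discs,
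\begin{equation}\label{e:V}
\P(E\cap E'\cap V\mid\cF)\ge c_\eps(R/R')^C\,\P(E\cap E'\mid\cF).
\end{equation}

\step{3} \emph{Two corridors.} Fix nets of $\partial B_{4R}$ and $\partial B_{R'/4}$, of mesh $w(4R)$ and $w(R'/4)$, with at most $C_\eps$ points. Consider two points of the first net at distance at least $\eps R/2$, and two points of the second at distance at least $\eps R'/2$. We join them, in the prescribed order, by curves $\zeta_i(s)=se^{\mathrm i\vartheta_i(s)}$, $4R\le s\le R'/4$, as follows. The angles are affine on $[4R,5R]$ and $[R'/5,R'/4]$. They are constant in between, where $\vartheta_2-\vartheta_1=\pi$, and $\vartheta_2-\vartheta_1\in(0,2\pi)$ throughout. With absolute constants, $|\zeta_i'|\le C$ and $|\zeta_1(s)-\zeta_2(s)|\ge ch(s)$. Since $|\zeta_i(s)|=s$, it follows that $|\zeta_1(s)-\zeta_2(s')|\ge c'h(s)$ for all $s,s'$.

Let $T_i=\bigcup_sB_{5w(s)}(\zeta_i(s))$. Let $F_\zeta$ be the event that $X$ does not connect $T_1$ to $T_2$ and that, for some pairs in $\cI$ and $\cI'$ and for $i=1,2$, it connects
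\[
p_i\text{ to }B_{w(4R)}(\zeta_i(4R)),\qquad p_i'\text{ to }B_{w(R'/4)}(\zeta_i(R'/4)).
\]
We claim that $E\cap E'\cap V\subset\bigcup_\zeta F_\zeta$. Choose $\zeta$ by rounding $a_i,a_i'$ to the nets, and suppose that a path in $X$ joins $T_1$ to $T_2$. For small $\theta$, no island meets both corridors, so the path meets $K\cup K'$. Its first point $y$ in $K\cup K'$ lies in $T_1$ or in an island meeting $T_1$. Hence $|y-\zeta_1(s)|\le7w(s)$ for some $s$.

If $y\in K$, then $|y|\le4R+2\theta\eps R$. This forces $s-4R\le C\theta\eps R$, so $|y-a_1|\le\eps R/2$, and $K$ connects $y$ to $a_1$ by (a). Similarly, if $y\in K'$, then $K'$ connects $y$ to $a_1'$. In the same way, the last point of the path in $K\cup K'$ is connected to $a_2$ or $a_2'$.

Between these two points, the path uses only $K$, $K'$ and islands touching them. It therefore stays in $B_{5R}$ or stays outside $B_{R'/5}$. This contradicts (b) or its outer version, and proves the claim.

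\step{4} \emph{Filling the corridors.} Whether $X$ connects $T_1$ to $T_2$ does not depend on the discs contained in $T_1\cup T_2$. Hence $F_\zeta$ is increasing in these discs. With probability at least $c_\eps(R/R')^C$, they form a chain of occupied rings of widths $w(s)$ along each $\zeta_i$. This event and $F_\zeta$ together imply $G$. Conditioning on all other discs and using FKG, we get
\[
\P(G\mid\cF)\ge c_\eps(R/R')^C\,\P(F_\zeta\mid\cF).
\]
Sum over the at most $C_\eps$ choices of $\zeta$, and use \eqref{e:good} and \eqref{e:V}. None of the exponents depends on $\eps$. \qed

\section{Static estimates and wild discs}\label{s:wild}

\subsection{A lower bound for the $4$-arm probability}

We use the OSSS inequality \cite{OSSS}, in the form stated in \cite[Section 2.3]{DRT}. If an algorithm determines a $\{0,1\}$-valued function of independent variables, then the variance of the function is at most $\sum_i\delta_i\mathrm{Inf}_i$. Here $\delta_i$ is the probability that variable $i$ is revealed, and $\mathrm{Inf}_i$ is the probability that resampling it changes the function.

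\begin{lemma}\label{l:low}
For $1\le r\le R$, one has $\pi_0(r,R)\gtrsim(r/R)^{2-c}$.
\end{lemma}

\begin{proof}
Fix a large integer $N$, put $L=Nk$, and let $k\to\infty$. Set
\[
S=\sup_{k\le s\le L}(s/k)^2\pi_0(k,s)\ge1 .
\]
Discard the discs of radius above $k/1000$. Group the others according to the square of a grid of mesh $k$ that contains their centre. Determine the crossing by exploring the occupied components of $W_L$ attached to a vertical grid line, and average over this line. By \eqref{e:occ}, every square is revealed with probability at most $CN^{-c_0}+o(1)$.

For the square centred at $z$, apply Remark \ref{r:arms} with $r=2k$, replacing $d_i$ by $d_i\vee2k$. By independence, \eqref{e:qm} and Proposition \ref{p:bdry}, its influence is at most
\[
C\pi_0(k,d_1)\Big(\frac{d_1}{d_2}\Big)^2\frac{d_2}L+o(1)\le\frac{CSk^2}{d_2L}+o(1).
\]
There are $O(4^i)$ squares with $d_2\asymp2^ik$, so the influences sum to at most $CS+o(1)$. OSSS and RSW now give $S\ge cN^{c_0}$ for large $k$.

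Choose $N$ large and use \eqref{e:qm}. For every large $k$, we find $s\in[\sqrt2k,Nk]$ with $s^2\pi_0(1,s)\ge2k^2\pi_0(1,k)$. Iterating this, and using \eqref{e:qm} and \eqref{e:poly} for the first and last steps, proves the lemma.
\end{proof}

\subsection{The effect of wild discs}

Let $M$ be large, $k_j=M^j$, $\An_j=\An(2k_j,k_{j+1}/2)$ and $\kappa=c_0/4$. Let $J_2,J_1,J_0$ be disjoint, possibly empty, finite intervals of integers, with union $J$. Write $d(j)=d$ for $j\in J_d$. Consider an event $E$ which requires:
\begin{itemize}
\item[--] four alternating arms across the smallest annulus containing all $\An_j$, $j\in J_2$;
\item[--] for $j\in J_1$, three alternating arms across $\An_j$ in a given half-plane;
\item[--] for $j\in J_0$, two arms of opposite types across $\An_j$ in a given quadrant.
\end{itemize}
Let $E^*$ be the event that $E$ holds for the tame discs together with some subfamily of the wild ones. Fix $t\in[0,\infty]$. For $j\in J_2$, put $\tau_j=\pi_t(1,k_{j+1})/\pi_t(1,k_j)$. For $j\in J_1\cup J_0$, let $\tau_j$ be any upper bound for $Q_t$ of the tame version of the event required in $\An_j$. Finally, set
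\[
\hat\tau_j=\tau_j\vee M^{-d(j)-\kappa},\qquad
\Pi(R)=\prod_{j\in J,\ k_j\le101R}\hat\tau_j\prod_{j\in J,\ k_j>101R}\tau_j .
\]

\begin{lemma}\label{l:wild}
For every sufficiently large $M$ there are $j_0(M)$ and $C_M$ such that, if $J\subset[j_0,\infty)$,
\[
Q_t(E^*)\le C_M\Big(\Pi(0)+\int R^2\,\Pi(R)\,\mu(\md R)\Big).
\]
\end{lemma}

\begin{proof}
The wild discs of $\eta\cup\eta^t$ form a Poisson process $\xi$ of intensity at most $2\nu$. Condition on the wild parts of both configurations, and fix a subfamily of each. There are at most $4^{|\xi|}$ choices. We may assume that no chosen disc contains the inner circle of some $\An_j$, $j\in J$, since $E$ requires a vacant arm there.

For $b=(x,r)$, let $g=||x|-r|$ be the distance from the origin to $\partial b$. If a chosen disc meets $\An_j$, then $g<k_{j+1}$ and $k_j\le101r$. Call it {\bf flat} at $j$ if moreover $g\le k_j$ and $r\ge k_{j+2}$. Give it the weight $\omega_j(b)=M^{1-\kappa}$ if it is flat at $j$, the weight $M^3$ if it meets $\An_j$ without being flat, and the weight $1$ otherwise. The second case occurs for at most four $j$, and the first for at most $\log_M^+(r/g)$. Thus
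\[
\prod_j\omega_j(b)\le\omega(b):=M^{12}(1+r/g)^{1-\kappa}.
\]

Suppose that one of the two subfamilies meets $\An_j$. We claim that, in the corresponding configuration, the arms required in $\An_j$ have conditional probability at most
\begin{equation}\label{e:one}
M^{-d(j)-\kappa}\prod_b\omega_j(b),
\end{equation}
the product being over that subfamily. There are three cases.

If a disc meets $\An_j$ without being flat, then \eqref{e:one} exceeds $1$.

If at least $d(j)$ discs are flat, then \eqref{e:one} is at least $M^{-3\kappa}$. By \eqref{e:vac}, this bounds the probability of a vacant arm.

In the remaining case, $d(j)=2$ and exactly one disc $b$ meets $\An_j$, this disc being flat. With $e=x/|x|$, it contains $\An_j\cap\{y\cdot e\ge2k_j\}$, because on that set
\[
|y-x|^2\le k_{j+1}^2-2rk_j+r^2\le r^2 .
\]
As $b\cap\An_j$ is connected, one of the two crossing components avoids $b$. It is then a component of $\Occ^\circ\cap\An_j$ contained in $\{y\cdot e<2k_j\}$, and it is flanked by two vacant arms in this half-plane. By Proposition \ref{p:bdry}, this has probability at most $CM^{-2}\le M^{-1-2\kappa}$ for $j\ge j_0$. The claim follows.

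The indices $j\in J_2$ for which no chosen disc meets $\An_j$ form at most $|\xi|+1$ intervals. Across each of them, the tame $4$-arm event holds at both times. By \eqref{e:qm}, this has probability at most $C\prod\tau_j$, the product being over the interval. An unmet annulus with $j\in J_1\cup J_0$ contributes $\tau_j$. All these events depend on disjoint sets of tame discs. Let $R_\xi$ be the largest radius in $\xi$, or $0$ if $\xi$ is empty. We obtain
\[
Q_t(E^*)\le C\,\E\Big[\Pi(R_\xi)\prod_{b\in\xi}C\omega(b)\Big].
\]
Since $\kappa>0$, we have $\int_{|x|\le100r}\omega(x,r)\,\md x\le C_Mr^2$. Hence $\E\prod_{b\in\xi}C\omega(b)\le C_M$ by \eqref{e:mom}. To conclude, use $\Pi(R_\xi)\le\Pi(0)+\sum_{(x,r)\in\xi}\Pi(r)$ and the Mecke formula.
\end{proof}

Take $J=J_2=\{j\ge j_0:r\le k_j,\ k_{j+1}\le R\}$. The lemma gives
\begin{equation}\label{e:star}
\pi_t^*(r,R)\le C_M\prod_{j\in J}\hat\tau_j .
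\end{equation}
By \eqref{e:qm}, $\tau_j\asymp\pi_t(k_j,k_{j+1})$ with constants independent of $M$. For $t=0$ and large $M$, Lemma \ref{l:low} therefore gives $\hat\tau_j=\tau_j$, so that $\pi_0^*\lesssim\pi_0$. Also $\P(\text{no wild disc})\,\pi_0\le\alpha_4\le\pi_0^*$. Thus, for $1\le r\le R$,
\begin{equation}\label{e:static}
\pi_0^*(r,R)\asymp\pi_0(r,R)\asymp\alpha_4(r,R)\asymp\alpha_4(R)/\alpha_4(r).
\end{equation}
Writing $u(r)=r^2\alpha_4(r)$, we deduce that
\begin{equation}\label{e:u}
(R/r)^c\lesssim u(R)/u(r)\le(R/r)^2,\qquad u(\ell(t))\asymp1/(t\wedge1),\qquad\ell(2t)\asymp\ell(t).
\end{equation}
In particular, $\ell(s)\lesssim(t/s)^{1/2}\ell(t)$ for $t\le s\le1$, while $\ell(s)=1$ for $s\ge1$. Hence, for every $a>0$ and $t>0$,
\begin{equation}\label{e:int}
\int_t^\infty e^{-s}u(\ell(s))\,\ell(s)^a\,\md s\le C_a\,e^{-t}\ell(t)^a .
\end{equation}

\section{Dynamical arm probabilities}\label{s:dyn}

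\subsection{Four arms}\label{ss:diff}

\begin{prop}\label{p:dyn}
Let $1\le m\le n$ and $t\in(0,\infty]$. For every sufficiently small $c>0$,
\begin{align}
&\pi_t(m,n)\asymp\alpha_4(m,n)&&\text{if }n\le\ell(t),\label{e:below}\\
&\pi_t(m,n)\asymp\alpha_4(m,n)^2\lesssim(m/n)^{2+c}&&\text{if }m\ge\ell(t),\label{e:above}
\end{align}
and in all cases
\begin{equation}\label{e:stardyn}
(n/m)^2\pi_t^*(m,n)\lesssim u(\ell(t))\,(\ell(t)/n)^c+(m/n)^c .
\end{equation}
\end{prop}

\begin{proof}
Write $\bar r=r\vee1$.

\step{1} \emph{The differential inequality.} By \eqref{e:qm} and \eqref{e:poly}, we may assume that $m$ and $n/m$ are large. Let $\cS$ be the set of tame discs centred in $\An(8m,n/8)$, and let $F=\P(A_4^\circ(m,n)\mid\eta_\cS)$. For every $\delta>0$,
\[
\sqrt F\le\delta\,\mathbf 1_{A_4^\circ(16m,n/16)}+F/\delta .
\]
For small $\delta$, (N3) and \eqref{e:qm} then give $Q_s(F)\asymp\pi_s(m,n)$, uniformly in $s\in[0,\infty]$.

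Suppose that adding $b=(x,r)\in\cS$ changes $A_4^\circ(m,n)$. Then $\Occ^\circ$ has four arms across $\An(m,|x|/2)$ and across $\An(2|x|,n)$. It also has four arms across $x+\An(\bar r,|x|/10)$. Otherwise, at most one component meeting $b$ would reach $\partial B_{|x|/10}(x)$, and $b$ could not change the number of crossing components.

These three events depend on disjoint sets of discs. A disc meeting $B_{|x|/10}(x)$ that is tame with respect to $x$ is also tame with respect to $0$. So the third event is contained in a translate of $A_4^*(\bar r,|x|/10)$. By (N1)--(N3) and \eqref{e:qm},
\[
Q_s(D_bF)\lesssim\pi_s(m,n)\,\pi_s^*(\bar r,|x|/10).
\]
Integrating \eqref{e:russo} gives, for $0\le t\le t'\le\infty$,
\begin{equation}\label{e:di}
0\le\log\frac{\pi_t(m,n)}{\pi_{t'}(m,n)}\le C+C\int_t^{t'}e^{-s}\int\!\!\int_{m/2}^n\mathbf 1_{\{k\ge\bar r\}}\,k^2\pi_s^*(\bar r,k)\,\frac{\md k}k\,\mu(\md r)\,\md s .
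\end{equation}
By \eqref{e:static} and \eqref{e:u}, $k^2\pi_s^*(\bar r,k)\lesssim\bar r^2u(k)$. On the time interval $[0,t]$, the right-hand side of \eqref{e:di} is thus at most $C+Ctu(n)$. This proves \eqref{e:below}.

\step{2} \emph{Superquadratic decay.} By \eqref{e:russo} for $f_L$ and \eqref{e:pivlow},
\[
\int_0^1L^2\pi_s(1,L)\,\md s\lesssim1\qquad(L\ge1).
\]
Put $s_i=2^{-i}(t\wedge1)$, $\ell_i=\ell(s_i)$ and $v_i=\ell_i^2\pi_t(1,\ell_i)$, and take $L=\ell_N$. Let $i\le N$ and $s\in[s_{i+1},s_i]$. By \eqref{e:qm}, \eqref{e:below} and (N1),
\[
L^2\pi_s(1,L)\gtrsim L^2\alpha_4(\ell_i)\,\pi_t(\ell_i,L)\asymp\frac{v_N}{s_iv_i}.
\]
Hence $v_NS_N\le C$, where $S_N=\sum_{i\le N}1/v_i$. This says that $S_N-S_{N-1}\ge S_N/C$, so $S_N\ge(1+c)^{N-i}S_i$. It follows that $v_N\le C(1+c)^{-(N-i)}v_i$. Since $\ell_0=\ell(t)$ and $\ell_{i+1}\asymp\ell_i$, we obtain
\begin{equation}\label{e:sq}
\pi_t(m,n)\lesssim(m/n)^{2+c}\qquad(\ell(t)\le m\le n).
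\end{equation}

\step{3} \emph{Conclusion.} Use \eqref{e:star} with $M$ large. If $k_{j+1}\le\ell(t)$, then $\hat\tau_j=\tau_j$, by \eqref{e:below} and Lemma \ref{l:low}. If $k_j\ge\ell(t)$, then $\hat\tau_j\le M^{-2-c}$, by \eqref{e:sq}. Up to a constant, $(n/m)^2\pi_t^*(m,n)$ is therefore at most
\[
u(n)\ \text{ if }n\le\ell(t),\qquad u(\ell(t))(\ell(t)/n)^c\ \text{ if }m\le\ell(t)\le n,\qquad(m/n)^c\ \text{ if }\ell(t)\le m.
\]
This proves \eqref{e:stardyn}. Insert it in \eqref{e:di}, with $t'=\infty$ and $m\ge\ell(t)$. By \eqref{e:mom} and \eqref{e:int}, the right-hand side is at most
\[
C+C\int_t^\infty e^{-s}\big[u(\ell(s))(\ell(s)/m)^c+1\big]\md s\le C' .
\]
Since $\pi_\infty=\pi_0^2$, this and \eqref{e:sq} prove \eqref{e:above}.
\end{proof}

From \eqref{e:above} with $t=\infty$ and \eqref{e:static}, we also get
\begin{equation}\label{e:Phi}
\Phi_L(r)\lesssim(r/R)^c\,\Phi_L(R)\qquad(1\le r\le R\le L).
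\end{equation}

\subsection{Boundary arms}

\begin{lemma}\label{l:dynb}
For $d\in\{0,1\}$ and fixed $M\ge8$,
\[
\limsup_{k/\ell(t)\to\infty}Q_t(H_d(k,Mk))\le CM^{-2d-2},
\]
with $C$ independent of $M$.
\end{lemma}

\begin{proof}
We average over the position of the boundary. For $0\le v\le k/4$, push each line bounding the half-plane or quadrant outwards by $v$, and replace the annulus by $\An(k+v,Mk-v)$. Let $H^v$ be the resulting arm event. It contains $H_d(k,Mk)$ and is contained in a translate of $H_d(2k,Mk/2)$. Let $F$ be the average of $\mathbf 1_{H^v}$ over $v$. Then $Q_t(H_d(k,Mk))\le Q_t(F)$ and $\E F\le CM^{-d-1}+o(1)$. It remains to show that $Q_t(F)-Q_\infty(F)\to0$. From now on, constants may depend on $M$.

Suppose that adding $b=(x,r)$, with $r\le k$, changes $H^v$. Let $\delta_v$ be the distance from $x$ to the bounding lines and circles. We record two consequences.

First, there are four arms across $x+\An(\bar r,\delta_v)$. Indeed, $H^v$ is determined by the number of occupied crossing components and by the lateral sides that each of them touches. So the argument of Step 1 above applies.

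Second, a vacant path joins $b$ to $\partial B_k(x)$. This is clear if $b$ destroys $H^v$, since $b$ then meets a vacant arm. If $b$ creates $H^v$, cut the domain along the vacant arms of the new configuration. One of the pieces has an occupied arm only after $b$ is added. Before that, a vacant path joins the two lateral sides of this piece. This path meets $b$, and one of these sides is a vacant arm.

For $m\in\{2^i\bar r:i\ge0\}$, the set of $v$ with $m\le\delta_v\vee\bar r<2m$ has length at most $Cm$. For such $v$, the two consequences imply translates of $A_4^*(\bar r,m)$ and of the tame vacant arm event in $\An(4m/\rho,k)$. These depend on disjoint sets of discs. Use (N1), (N2), \eqref{e:vac}, and \eqref{e:stardyn} with $c<c_0$. We get
\[
\|D_bF\|_s\lesssim\sum_{m\le Ck}\frac mk\,\pi_s^*(\bar r,m)^{1/2}\Big(\frac mk\Big)^{c_0/2}
\lesssim\frac{\bar r}k\Big[u(\ell(s))\Big(\frac{\ell(s)}k\Big)^c+\Big(\frac{\bar r}k\Big)^c\Big]^{1/2}.
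\]
Only discs meeting $B_{Mk}$ contribute, and for $r>k$ we use $|D_bF|\le1$. Then \eqref{e:russo} and \eqref{e:int} give
\[
Q_t(F)-Q_\infty(F)\lesssim(\ell(t)/k)^c+\int\bar r^2\min\{1,\bar r/k\}^c\,\mu(\md r).
\]
This tends to $0$ by dominated convergence.
\end{proof}

\section{Crossings of boxes --- proofs of the main results}\label{s:main}

Set $\mathcal E_t=\int Q_t(D_bf_L)\,\nu(\md b)$. By \eqref{e:russo},
\begin{equation}\label{e:E}
\Cov(f_L(\eta),f_L(\eta^t))=\int_t^\infty e^{-s}\mathcal E_s\,\md s,\qquad
2\P(f_L(\eta)\ne f_L(\eta^t))=\int_0^te^{-s}\mathcal E_s\,\md s .
\end{equation}

\subsection{Pivotal estimates}

\begin{prop}\label{p:piv}
One has $\mathcal E_0\lesssim u(L)$. If $\ell=\ell(t)\le L$, then $\mathcal E_t\lesssim u(\ell)\Psi(\ell)+\Lambda_L$, where
\[
\Psi(m)=\Phi_L(m)+\int_{[m,\infty)}\Big(\frac m{R\wedge L}\Big)^cR^2\,\Phi_L(R)\,\mu(\md R).
\]
\end{prop}

\begin{proof}
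Use the notation of Lemma \ref{l:wild}, write $\ell=\ell(t)$, and put
\[
\sigma_j=M^2\pi_t(1,k_{j+1})/\pi_t(1,k_j),\qquad\hat\sigma_j=\sigma_j\vee2M^{-\kappa}.
\]

\step{1} \emph{Choice of $M$.} If $k_{j+1}\le\ell$, then $\sigma_j\ge cM^c$, by \eqref{e:below} and \eqref{e:u}. If $k_j\ge\ell$, then $cM^{-2+c}\le\sigma_j\le CM^{-c}$, by \eqref{e:above} and \eqref{e:u}. Fix $M$ large. Then $\hat\sigma_j=\sigma_j$ in the first range, and $\hat\sigma_j\le M^{-c}$ in the second, with a smaller $c$.

Consider a tame boundary event of index $d\le1$ in $\An_j$, as in Remark \ref{r:arms}. By Proposition \ref{p:bdry}, its $Q_t$ is at most $CM^{-d-1}$ for large $j$. By Lemma \ref{l:dynb}, it is at most $CM^{-d-2}$ when $k_j/\ell$ is large. We may therefore take
\[
\tau_j=\tfrac12M^{-d}\sigma_j
\]
for all but boundedly many $j$, and $\tau_j=1$ for the others. These exceptions cost a constant factor, because $\sigma_j\asymp1$ now that $M$ is fixed.

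\step{2} \emph{Integration over the centre.} For $r\ge1$, let
\[
N(r)=r^{-2}\int Q_t(D_{(z,r)}f_L)\,\md z .
\]
Since $D_{(z,r)}f_L$ increases with $r$, we have $\mathcal E_t\lesssim\int\bar r^2N(\bar r)\,\mu(\md r)$. Trivially $N(r)\lesssim1$ when $r\gtrsim L$.

Otherwise, let $j_-$ be the least $j\ge j_0$ with $k_j\ge r$, and let $j_+>j_-$ be the largest $j$ with $k_j\le L$. Given $z$, let $i_1$ and $i_2$ be the least indices $j\ge j_-$ with $k_j\ge d_1$ and $k_j\ge d_2$ respectively, both capped at $j_+$. By Remark \ref{r:arms}, $D_{(z,r)}f_L\ne0$ implies the event $E^*$ centred at $z$, with
\[
J_2=[j_-,i_1-1),\qquad J_1=[i_1,i_2-1),\qquad J_0=[i_2,j_+).
\]
The relevant $z$ with given $(i_1,i_2)$ occupy an area at most $Ck_{i_1}k_{i_2}$, whereas $\prod_{j\in J}M^{-d(j)}\asymp r^2/(k_{i_1}k_{i_2})$. The factors $1/2$ from Step 1 contribute at most $C2^{-(j_+-i_1)}$, which is summable over $i_1\le i_2\le j_+$. Lemma \ref{l:wild} thus gives
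\[
N(r)\lesssim\Gamma(0)+\int R^2\,\Gamma(R)\,\mu(\md R),\qquad
\Gamma(R)=\prod_{\substack{j_-\le j<j_+\\k_j\le101R}}\hat\sigma_j\prod_{\substack{j_-\le j<j_+\\k_j>101R}}\sigma_j .
\]

\step{3} \emph{Evaluation.} For $t=0$, we have $\Gamma(R)\asymp u(L)/u(r)\lesssim u(L)$, which proves the first assertion. For $\ell\le L$ and $r\le L$, put $m=r\vee\ell$. The products of the $\sigma_j$ telescope. By Proposition \ref{p:dyn} and Step 1,
\[
\Gamma(R)\lesssim\frac{u(m)}{u(r)}\times\begin{cases}\Phi_L(m),&R<m,\\(m/(R\wedge L))^c\,\Phi_L(R),&R\ge m.\end{cases}
\]
Hence $N(r)\lesssim u(\ell)\Psi(\ell)$ for $r\le\ell$, and $N(r)\lesssim\Phi_L(r)+\Lambda_L$ for $r>\ell$. Integrate against $\bar r^2\mu(\md r)$ to conclude.
\end{proof}

\subsection{Proofs of Theorems \ref{t:sharp}, \ref{t:cov} and \ref{t:tail}}

\begin{proof}[Proof of Theorem \ref{t:cov}]
\emph{Upper bound in \eqref{e:cov}.} If $\ell(t)>L$, then $t<1$ and the bound is trivial. Otherwise, insert Proposition \ref{p:piv} in \eqref{e:E}. By \eqref{e:Phi} and \eqref{e:int},
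\[
\int_t^\infty e^{-s}u(\ell(s))\,\Phi_L(\ell(s))\,\md s\lesssim e^{-t}\Phi_L(\ell(t)).
\]
For each $R\ge1$, apply \eqref{e:int} on the time interval where $\ell(s)\le R\wedge L$. This gives
\[
\int_t^\infty e^{-s}u(\ell(s))\Big(\frac{\ell(s)}{R\wedge L}\Big)^c\mathbf 1_{\{\ell(s)\le R\}}\,\md s\lesssim e^{-t}.
\]
By Fubini's theorem, the remaining terms contribute at most $Ce^{-t}\Lambda_L$.

\smallskip
\emph{Lower bound in \eqref{e:cov}.} For $r\ge1$, we have $\int Q_\infty(D_{(z,r)}f_L)\,\md z\gtrsim r^2\Phi_L(r)$. For $r\le4L$, this follows from \eqref{e:pivlow}. For $r>4L$, the disc covers $W_L$ whenever $|z|\le r/2$, and $\P(f_L=-1)\ge c$. Hence $\mathcal E_s\ge\mathcal E_\infty\gtrsim\Lambda_L$ for all $s$, which gives the term $e^{-t}\Lambda_L$.

Next, \eqref{e:pivlow} with $r\in[\rho,1/\rho]$ gives
\begin{equation}\label{e:Elow}
\mathcal E_s\gtrsim L^2\pi_s(1,L).
\end{equation}
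If $\ell(s)\le L$, the right-hand side is of order $u(\ell(s))\Phi_L(\ell(s))$, by Proposition \ref{p:dyn}. When $\ell(t)\le L$, integrating over $[t,t+(t\wedge1)]$ and using \eqref{e:u} gives the term $e^{-t}\Phi_L(\ell(t))$. When $\ell(t)>L$, we have $t<t':=1/u(L)\lesssim1$, and $cL\le\ell(t')\le L$. The covariance at time $t$ is at least that at time $t'$, which is at least $c$.

\smallskip
\emph{Proof of \eqref{e:flip}.} We have $\mathcal E_s\le\mathcal E_0\lesssim u(L)$ for all $s$. If $s\le1/u(L)$, then $\ell(s)\gtrsim L$, so $\mathcal E_s\gtrsim u(L)$ by \eqref{e:Elow}, \eqref{e:below} and \eqref{e:qm}. Now use \eqref{e:E}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
By \eqref{e:Phi}, $\Phi_L(r)\lesssim\min\{1,r/L\}^c$. So $\Lambda_L\to0$, by \eqref{e:mom} and dominated convergence. If $t_Lu(L)\to\infty$, then $\ell(t_L)/L\to0$ by \eqref{e:u}, and the covariance tends to $0$. If $t_Lu(L)$ is bounded along a subsequence, then $t_L\to0$ and $\ell(t_L)\gtrsim L$ along it, and the covariance is bounded below. The second equivalence follows from \eqref{e:flip}.
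\end{proof}

\begin{proof}[Proof of Theorem \ref{t:tail}]
Since $Q_t(f_L)=\E e^{-t|\gamma_L|}$, we have $\E|\gamma_L|=\mathcal E_0\asymp u(L)$, and the covariance equals $C(t)=\E[e^{-t|\gamma_L|};|\gamma_L|>0]$. For real $n\ge1$, put
\[
p(n)=\P(0<|\gamma_L|\le n),\qquad\Theta(n)=\Phi_L(\ell(1/n))+\Lambda_L .
\]
Then $p(n)\le eC(1/n)\lesssim\Theta(n)$. Also $\Theta(n')\asymp\Theta(n)$ for $n\le n'\le2n$. So, for $n\ge K\ge1$,
\[
cK^{-C}\Theta(n)\le C(K/n)\le p(n)+\sum_{i\ge0}e^{-2^iK}p(2^{i+1}n)\le p(n)+Ce^{-K}\Theta(n).
\]
A large fixed $K$ gives the lower bound for $n\ge K$. For $n\le K$, use $p(n)\ge p(1)=\lim_{t\to\infty}e^tC(t)\gtrsim\Theta(1)$.
\end{proof}

\appendix
\section{Proof of Proposition \ref{p:bdry}}

We count extreme points of large components, as is classical on the lattice (see \cite{Wer}, and \cite{BPY} for unit discs). We may assume that $M$ is large.

\subsection{The events with one occupied arm}

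We first treat $H_0$, and $H_1$ with the pattern vacant-occupied-vacant. Let $\Sigma=\R^2$ if $d=1$, and $\Sigma=\{y_2\ge0\}$ if $d=0$. Up to a symmetry, the event implies the following event $E$: some crossing component $\cC$ of $\Occ\cap\Sigma\cap\An(k,Mk)$ lies in $\{y_1>0\}$. Discard the discs of radius at least $k/2$. The others have connected intersections with $\Sigma\cap\An(k,Mk)$.

Apply Lemma \ref{l:comp} to such components, with $V_\cC$ the existence of a vacant circuit in $\An(4k,8k)$. At most one of them satisfies $\eta\setminus\cC\in V_\cC$. If one does, it contains every occupied path in $\Sigma\cap\An(k,Mk)$ that crosses $\An(4k,8k)$. Hence $\P(F)\ge c\,\P(E)$, where $F$ is the event that $\Occ\cap\Sigma\cap B_{Mk}$ connects $B_k$ to $\partial B_{Mk}$, but does not connect $B_{4k}$ to $\{y_1\le0\}\setminus B_{8k}$.

The event $F$ is increasing in the discs contained in $B_{4k}$. By FKG, we can add an occupied circuit in $\An(k,2k)$ at the cost of a constant factor. Call the resulting event $F'$.

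Translate $F'$ by $z\in B_{Mk/4}$, where $z\in20k\mathbb Z^2$ if $d=1$ and $z\in20k\mathbb Z\times\{0\}$ if $d=0$. The translated event gives a component of $\Occ\cap\Sigma\cap B_{Mk/2}$ which crosses $\An(Mk/3,Mk/2)$ and has all its leftmost points in $B_{8k}(z)$. Distinct $z$ give distinct components, and there are at least $cM^{d+1}$ values of $z$. By \eqref{e:number}, $\P(F')\le CM^{-d-1}$.

\subsection{The event with two occupied arms}

Let $P(r,R)$ be the probability of $H_1(r,R)$ with the pattern occupied-vacant-occupied, and let $h(M)=\limsup_kP(k,Mk)$. Put $R'=2^{10}R$, $L=MR/2$ and $\Sigma=\{y_2\ge R\}$, and let $R\to\infty$. We apply Lemma \ref{l:glue} with
\[
\Omega=(\Sigma\cup B_{2R'})\cap\An(R/8,L),\qquad Z=\emptyset,\qquad\cI'=(\partial B_L)^2,
\]
and with $\cI$ the set of pairs of points connected in $\Occ^\circ\cap B_{R/2}$.

\step{1} \emph{Lower bound on $\P(G)$.} We have $\P(I(8R))\ge c$. To see this, take a thin occupied chain of rings along the horizontal axis, making a detour around the origin at radius $R/16$. Add two vacant chains along the vertical axis across $\An(R/8,8R)$, and choose $p_1,p_2$ near $(\pm R/4,0)$.

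The event $I'(R'/8)$ holds if our three arms cross $\Sigma\cap\An(R'/8,L)$ and a vacant arm crosses $\An(R'/8,2R')$ in the cone $\{y_2\le-2|y_1|\}$. For tame discs, these two events are independent. So $\E q'\ge cP(R,2L)-o(1)$.

Conversely, $I'(R'/8)$ implies that the three arms cross $\Sigma\cap\An(4R',L)$, which is an $\cF$-measurable event. So $\P(q'>0)\le P(8R',L/2)+o(1)$. As $q$ and $q'$ are independent, we get, for small $\delta$,
\begin{equation}\label{e:Glow}
\P(G)\ge c_\delta\big(cP(R,2L)-\delta P(8R',L/2)\big)-o(1).
\end{equation}

\step{2} \emph{Upper bound on $\P(G)$.} Let $\tilde\Omega=\Omega\cup B_{R/8}$. On $G$, two points of the arc $\Sigma\cap\partial B_L$ are connected in $\Occ^\circ\cap\tilde\Omega$ but not in $\Occ^\circ\cap\Omega$. Passing to a subpath, we find a simple path $\zeta$ in $\Occ^\circ\cap\tilde\Omega$ whose endpoints have this property, and which meets $\partial B_L$ only at these endpoints.

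The path $\zeta$ and a subarc of $\Sigma\cap\partial B_L$ bound a closed Jordan domain $\Delta$. Since the complement of $\tilde\Omega$ is connected, $\Delta\subset\tilde\Omega$. The two ends of $\zeta$ are not connected in $\Occ^\circ\cap\Delta\cap\Omega$. By duality, a vacant path in $\Delta\cap\Omega$ joins $\partial B_L$ to $B_{R/8}$. Outside an event of probability $o(1)$, it is also vacant for $\Occ$.

This vacant path reaches height at most $R/8$, while all points of $\Delta\setminus B_{2R'}$ have height at least $R$. Now translate by $z\in5R'\mathbb Z^2\cap B_{L/4}$. We obtain a component of $B_{L/2}\setminus\Occ$ which crosses $\An(L/3,L/2)$, and whose closure has all its lowest points in $B_{2R'}(z)$. Distinct $z$ give distinct components. By duality, their number exceeds the number of occupied crossing components of this annulus by at most one. So \eqref{e:number} gives $\P(G)\le CM^{-2}+o(1)$.

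\step{3} Combining this with \eqref{e:Glow} yields
\[
h(M)\le C_\delta M^{-2}+C\delta\,h(2^{-15}M).
\]
Choose $\delta$ with $C\delta\le2^{-31}$ and iterate. This shows that $M^2h(M)$ is bounded. \qed

\end{document}
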